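\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[centering]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\quo}{/\!/}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
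\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\title[Affine closures and simple rings of differential operators]{Affine closures of cotangent bundles and simple rings of differential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a non-singular quasi-affine variety such that the affine closure of $T^*Y$ is a symplectic variety. We prove that the ring of differential operators on half-forms on $Y$ is simple. No group action on $Y$ is required. The geometric reason is that every singularity of such an affine closure has a Hamiltonian $\bC^*$-action on its transversal slice. The theorem applies to all quotients of non-singular affine varieties by reductive groups. It gives the simplicity conjecture of Levasseur--Stafford for every $\bQ$-Gorenstein quotient, and its half-form version for every quotient.
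\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantization of a non-singular affine symplectic variety is a simple ring. For symplectic varieties in the sense of Beauville \cite{Bea00} this fails, because a singular symplectic leaf can support a two-sided ideal. Deciding when such ideals exist is a basic problem, both in geometric representation theory and in the theory of differential operators on singular varieties.

We study it for the varieties arising from cotangent bundles. Let $Y$ be an irreducible non-singular quasi-affine variety, and let
\[
\cZ_Y\coloneqq\Spec\cO(T^*Y)
\]
be the \emph{affine closure} of $T^*Y$. Fu and Liu proposed this construction as a source of symplectic varieties. They proved that $\cZ_Y$ is symplectic when $Y$ is a horospherical homogeneous space \cite{FL25a}, and when $Y$ is the regular locus of the quotient of a $2$-large action \cite{FL26}.

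The natural candidate for a quantization of $\cZ_Y$ is the ring $\cD^{1/2}(Y)$ of \emph{differential operators on half-forms}. It is the ring of global sections of the sheaf of algebras generated by $\cO_Y$ and by elements $\hat\xi$, depending linearly on a vector field $\xi$, subject to
\begin{equation}\label{eq.half}
[\hat\xi,f]=\xi(f),\qquad \widehat{f\xi}=\tfrac12(f\hat\xi+\hat\xi f),\qquad [\hat\xi,\hat\zeta]=\widehat{[\xi,\zeta]}.
\end{equation}
A square root of $K_Y$ need not exist. If $K_Y$ is torsion, then $\cD^{1/2}(Y)$ is isomorphic to the usual ring $\cD(Y)$. Our main result is the following.

\begin{thm}\label{thm.main}
Let $Y$ be an irreducible non-singular quasi-affine variety such that $\cZ_Y$ is a symplectic variety.
\begin{enumerate}
\item The variety $\cZ_Y$ has terminal singularities, and the transversal slice to each leaf in its singular locus carries a non-trivial Hamiltonian $\bC^*$-action.
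\item The symbol map $\gr\cD^{1/2}(Y)\to\cO(T^*Y)$ is an isomorphism.
\item The ring $\cD^{1/2}(Y)$ is a simple Noetherian domain.
\end{enumerate}
\end{thm}

Among homogeneous spaces, simplicity was known for basic affine spaces \cite{LS06}, and for $G/[P,P]$ with $P$ a maximal parabolic subgroup and $G$ not of type $E$ or $F$ \cite{Hsu26}. Those proofs use explicit Fourier transforms. By \cite{FL25a}, Theorem \ref{thm.main} covers all quasi-affine horospherical homogeneous spaces.

Our main application concerns the following question of Levasseur and Stafford \cite{LS89}, usually stated as a conjecture (see also \cite{Sch95,SVdB97}).

\begin{conjecture}\label{conj.LS}
If $V$ is a representation of a reductive group $G$, then $\cD(V\quo G)$ is simple.
\end{conjecture}

This was established for finite groups \cite{Lev81}, for the classical rings of invariants \cite{LS89}, for tori \cite{MVdB98} and for certain representations of $\mathrm{SL}_2$ \cite{VdB96}. An analog for linearly reductive groups in positive characteristic is proved in \cite{SVdB97}.

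\begin{thm}\label{thm.quot}
Let $G$ be a reductive group, $V$ an irreducible non-singular affine $G$-variety, and $Z\coloneqq V\quo G$.
\begin{enumerate}
\item The ring $\cD^{1/2}(Z_{\reg})$ is simple.
\item If $Z$ is $\bQ$-Gorenstein, then $\cD(Z)$ is simple.
\end{enumerate}
\end{thm}

There is no largeness assumption here. We make no claim about the untwisted ring when $K_Z$ is not $\bQ$-Cartier.

The link between parts (1) and (3) of Theorem \ref{thm.main} is the following local statement (see \S\,\ref{s.quant} for the terminology).

\begin{thm}\label{thm.nofd}
Let $S$ be a conical symplectic variety with terminal singularities which has a non-zero integral Hamiltonian. If $B$ is an even quantization of $S$, then $B/(\hbar-1)$ has no non-zero finite dimensional module.
\end{thm}

Losev, Mason-Brown and Matvieievskyi conjecture that the canonical quantization of any conical symplectic variety is simple \cite[\S\,5.5]{LMBM}; see also \cite[Conjecture 3.1]{Los21}. For terminal singularities the canonical quantization is the even one \cite{Los12}. So Theorem \ref{thm.main} confirms their prediction for all the varieties $\cZ_Y$ above, whether or not they are conical. Our method does not reach the general conjecture, since it says nothing about slices without a torus action.

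\section{Even quantizations}\label{s.quant}

We work over $\bC$, except in \S\,\ref{ss.Frob}.

\subsection{Symplectic varieties}

An affine symplectic variety $X$ is \emph{graded} if $\cO(X)=\bigoplus_{i\geq0}\cO(X)_i$ and the symplectic form $\omega$ has some degree $d>0$. It is \emph{conical} if moreover $\cO(X)_0=\bC$. We write $E$ for the derivation equal to $i/d$ on $\cO(X)_i$, so that
\[
E\{f,g\}=\{Ef,g\}+\{f,Eg\}-\{f,g\}.
\]
We use the following results.
\begin{itemize}
\item[(F1)] A symplectic variety has rational Gorenstein singularities \cite{Bea00}. It has finitely many symplectic leaves, and the normalization of a leaf closure is a symplectic variety \cite{Kal06}. It is terminal if and only if it has no leaf of codimension two \cite{Nam01}.
\item[(F2)] The formal neighborhood of a point of a symplectic variety is isomorphic, with its form, to that of the vertex of a conical symplectic variety. This is Kaledin's conjecture, proved in the recent preprint of Xu and Zhuang \cite[Theorem 1.2 and the discussion following it]{XZ26}.
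\item[(F3)] A point of a klt variety has arbitrarily small analytic neighborhoods whose regular locus has finite fundamental group \cite{Bra21}.
\end{itemize}

\begin{lem}\label{lem.inner}
Let $S$ be a conical symplectic variety. Every Poisson derivation of $\cO(S)$, and every continuous Poisson derivation of $\widehat\cO_{S,0}$, is Hamiltonian.
\end{lem}

\begin{proof}
It suffices to treat a homogeneous derivation. It corresponds to a closed regular $1$-form on $S_{\reg}$. This form is exact, because $H^1(S_{\reg},\bC)=0$ by (F3).
\end{proof}

\subsection{Quantizations and Hamiltonians}

\begin{defn}
An even quantization of a graded symplectic variety $X$ is a non-negatively graded algebra $B$, free over $\bC[\hbar]$ with $\deg\hbar=d$, together with
\begin{enumerate}
\item a graded Poisson isomorphism $B/\hbar B\cong\cO(X)$, where $\{a,b\}\coloneqq[a,b]/\hbar$;
\item a graded anti-involution $\sigma$ such that $\sigma(\hbar)=-\hbar$ and $\sigma\equiv\mathrm{id}\bmod\hbar$.
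\end{enumerate}
\end{defn}

The algebra $B/(\hbar-1)$ is filtered, with associated graded algebra $\cO(X)$. Elements of $B^+\coloneqq B^\sigma$ are called \emph{even}. We have $B=B^+\oplus\hbar B^+$ and $B^+/\hbar^2B^+=\cO(X)$. In particular a function of degree at most $d$ has a unique homogeneous even lift. The space $B^+$ is closed under $\{a,b\}$ and under $a\circ b\coloneqq(ab+ba)/2$. The basic example is the Weyl algebra $\cW_m$, with even generators $p_i,q_i$ $(1\leq i\leq m)$ and $[p_i,q_j]=\delta_{ij}\hbar$.

An \emph{action of $T\coloneqq\bC^*$ on $B$} will mean an action, possibly trivial, by graded $\bC[\hbar]$-algebra automorphisms commuting with $\sigma$. We speak of \emph{weights} for $T$ and of \emph{degrees} for the grading. An \emph{integral Hamiltonian} on a conical symplectic variety $S$ is a function $h\in\cO(S)_d$ such that $\{h,\cdot\}$ is diagonalizable with integer eigenvalues. We denote its even lift again by $h$.

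\begin{lem}\label{lem.lift}
Let $B$ be an even quantization of a conical symplectic variety. For an integral Hamiltonian $h$, the derivation $\{h,\cdot\}$ generates an action of $T$ on $B$. Every action of $T$ on $B$ arises in this way.
\end{lem}

\begin{proof}
A $\bC[\hbar]$-linear derivation of $B$ of degree zero which vanishes modulo $\hbar$ is zero. Indeed, its leading term in $\hbar$ is a Poisson derivation of degree at most $-d$, which vanishes by Lemma \ref{lem.inner}. For the first claim, apply this to the nilpotent part of $\{h,\cdot\}$. For the second, apply it to the difference between the generator of the action and $\{h,\cdot\}$, where $h$ is given by Lemma \ref{lem.inner}.
\end{proof}

\subsection{Slices}

For $x\in X$, let $\widehat B_x$ be the completion of $B$ at the preimage of $\fm_x$. This ideal is generated by a centralizing sequence, so it has the Artin--Rees property \cite[\S\,4.2]{MR} and completion is exact on finitely generated modules. The next result is an equivariant form of the decompositions of Kaledin \cite{Kal06} and Losev \cite[Appendix]{ES10}.

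\begin{prop}\label{prop.slice}
Let $B$ be an even quantization, with an action of $T$, of a graded symplectic variety $X$ with terminal singularities. Let $x\in X^T$ lie on a leaf of dimension $2m$. Then there is an isomorphism
\[
\widehat B_x\cong(\cW_m\otimes_{\bC[\hbar]}B_S)^{\wedge}
\]
compatible with $\hbar$, $\sigma$ and $T$. Here $S$ is a conical symplectic variety with terminal singularities whose vertex is a leaf, $B_S$ is an even quantization of $S$ with an action of $T$, and the $p_i,q_i$ are weight vectors.
\end{prop}

We call $S$ a \emph{transversal slice} at $x$.

\begin{proof}
The grading of $B$ gives a derivation $E$ of $\widehat B_x$ which commutes with $\sigma$ and satisfies $E\hbar=\hbar$. By (F2), $\widehat\cO_{X,x}$ is the completion of a conical symplectic variety, with its own derivation $E_0$. By Lemma \ref{lem.inner}, there is an even $g\in\widehat B_x$ such that $E-\{g,\cdot\}$ reduces to $E_0$ modulo $\hbar$. This derivation preserves the maximal ideal $\fm$ of $\widehat B_x$, and it has positive rational eigenvalues on $\fm/\fm^2$. The sum $B'$ of its generalized eigenspaces is therefore an even quantization of that conical variety, with completion $\widehat B_x$.

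Consider the group of continuous automorphisms of $\widehat B_x$ which commute with $\sigma$ and rescale $\hbar$. It is a pro-unipotent extension of a linear algebraic group, so its maximal tori are conjugate. After replacing $B'$ by a conjugate, we may thus assume that $T$ preserves $B'$ and its grading. Let $d'$ be the degree of $\hbar$ in $B'$.

If the vertex is not a leaf, there are homogeneous even weight vectors $p,q$ of positive degree such that $\{p,q\}$ does not vanish at the vertex. Then $\deg p+\deg q=d'$, so we may assume $\{p,q\}=1$. The commuting derivations $\{p,\cdot\}$ and $\{q,\cdot\}$ have negative degree, hence are locally nilpotent. Taylor's formula gives $B'=\cW_1\otimes B''$, where $B''$ is the centralizer of $p$ and $q$. It is graded and stable under $\sigma$ and $T$. We conclude by repeating this step.
\end{proof}

\section{Lowest weights}\label{s.weights}

In this section $S$ is a conical symplectic variety of dimension $2n$ with terminal singularities, $B$ is an even quantization and $h\neq0$ is an integral Hamiltonian. Put $R\coloneqq\cO(S)$ and $A\coloneqq B/(\hbar-1)$. Weight spaces are denoted by $R(k)$, $B(k)$, $A(k)$, and we put $A(<0)\coloneqq\bigoplus_{k<0}A(k)$, and so on. Our goal is the following.

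\begin{thm}\label{thm.weights}
There is a non-zero polynomial $b$, whose roots have positive real parts, such that $b(h)\in A\cdot A(<0)$.
\end{thm}

\subsection{Lowest weight modules}

For $\alpha\in\bC$, set
\[
C\coloneqq A(0)\Big/\sum_{k>0}A(k)A(-k),\qquad
\Delta_\alpha\coloneqq A\big/\bigl(A\cdot A(<0)+A(h-\alpha)\bigr).
\]
The element $h$ is central in $C$. It acts by $\alpha+k$ on the image of $A(k)$ in $\Delta_\alpha$, and for $k=0$ this image is $C/(h-\alpha)$. The module $N_\alpha\coloneqq\gr\Delta_\alpha$ is the quotient of $R$ by a bihomogeneous ideal containing $R(<0)$.

We call $\alpha$ \emph{isolated} if $C/(h-\alpha)$ is non-zero and finite dimensional. In this case $N_\alpha$ is supported on
\[
\Lambda\coloneqq\{y\in S\mid\lim_{t\to0}t\cdot y=0\},\qquad t\in T.
\]
This is the zero set of the functions of positive degree and non-positive weight. We have $\dim\Lambda\leq n$ by Lemma \ref{lem.isotropic}. For a finitely generated bigraded $R$-module $N$ supported on $\Lambda$, the series $H_N(t)\coloneqq\sum_k\dim N(k)\,t^k$ is a rational function with a pole of order $\dim N$ at $t=1$. Write
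\[
H_N(e^{-s})=c_0(N)s^{-n}+c_1(N)s^{1-n}+O(s^{2-n}).
\]
The following inequality is proved in Appendix \ref{s.app}.

\begin{prop}\label{prop.positive}
If $N$ is a bigraded quotient of $R$, supported on $\Lambda$ and of dimension $n$, then $c_1(N)>0$.
\end{prop}

We shall also use a theorem of Etingof and Schedler \cite{ES10}. Let $P$ be an affine Poisson scheme with finitely many leaves, defined by an ideal $I$ in an affine space $U$. Put $\xi_f\coloneqq\{f,\cdot\}$. Then the right $\cD(U)$-module
\[
M(P)\coloneqq\cD(U)\Big/\Bigl(I\cD(U)+\sum_f\xi_f\cD(U)\Bigr)
\]
has singular support in the union of the conormal bundles of the leaves. Hence it is holonomic, and $\cO(P)/\{\cO(P),\cO(P)\}$ is finite dimensional. (The proof does not use that $P$ is reduced.)

\begin{lem}\label{lem.finite}
The subspace $\sum_{k>0}R(k)R(-k)+\{R(0),R(0)\}$ has finite codimension in $R(0)$. In particular, $C/[C,C]$ is finite dimensional.
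\end{lem}

\begin{proof}
The Poisson algebra $R(0)/\sum_{k>0}R(k)R(-k)$ is the ring of the fixed scheme $S^T$. For a leaf $\cL$ of $S$, the tangent spaces of the manifold $\cL^T$ are spanned by the $\xi_f$ with $f\in R(0)$. So $S^T$ has finitely many leaves.
\end{proof}

\subsection{Characters}

We show that an isolated $\alpha$ can be read from $H_{N_\alpha}$. Consider
\[
H\coloneqq R(0)\big/\operatorname{span}\bigl\{\{a,b\}+kab\bigm|k\in\bZ,\ a\in R(k),\ b\in R(-k)\bigr\}.
\]
Multiplication by $e^{-h}$ identifies $H$ with the weight zero part of $Re^{-h}/\{R,Re^{-h}\}$. Under this identification, the action of $E$ becomes the operator $E-h$ on $H$. The computation of its eigenvalues below follows that of the weights of $M(S)$ in \cite{PS17}.

\begin{lem}\label{lem.gap}
The operator $E-h$ on $H$ is annihilated by a non-zero polynomial $\beta$ whose roots lie in $\{-n\}\cup[2-n,\infty)$.
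\end{lem}

\begin{proof}
Since $E$ normalizes the Hamiltonian vector fields, left multiplication by $E$ is an endomorphism of the holonomic module $M(S)$. Let $\beta$ be its minimal polynomial. Then $\beta(E)=\sum\xi_{f_i}P_i$ for some differential operators $P_i$ from $\cO(U)$ to $R$. Applying this identity to extensions to $U$ of the functions in $Re^{-h}$, we get $\beta(E-h)=0$ on $H$.

Let $\lambda$ be a root of $\beta$, and let $M_\lambda\neq0$ be the corresponding direct summand of $M(S)$. Choose a leaf $\cL$ which is open in $\Supp M_\lambda$, and a point $x\in\cL$. Write the formal neighborhood of $x$ as that of $\bC^{2m}\times S'$, with $S'$ a transversal slice. Choose formal coordinates $(p,q,y)$ on $U$ adapted to this product.

Near $x$, the module $M_\lambda$ is the direct image of a flat bundle on $\cL$. Formal flat sections of the dual bundle give a non-zero finite dimensional space of homomorphisms
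\[
M_\lambda\longrightarrow\bC[[p,q]]\,dp\,dq\otimes\bC[[y]]^*,
\]
where $*$ denotes the continuous dual. Choose an eigenvector for $E$ in this space, and let $u\neq0$ be the image of $1\in M(S)$. Then $uI=0$ and $uE=\lambda u$. Moreover $u\xi_F=0$ for every formal function $F$, because $\xi_F=\sum_j\xi_{x_j}\circ\partial F/\partial x_j$ for linear coordinates $x_j$ on $U$.

Taking $F=p_i,q_i$ shows that $u=dp\,dq\otimes\phi$ with $\phi\in\widehat\cO_{S',0}^{\,*}$. By Lemma \ref{lem.inner},
\[
E=\tfrac12\sum(p_i\partial_{p_i}+q_i\partial_{q_i})+E_{S'}+\xi_g
\]
for some $g$. Hence $(\lambda+m)\phi=\phi\circ E_{S'}$. It follows that $\lambda\in[-m,\infty)$, and that $\lambda=-n$ if $m=n$. As $S$ is terminal, either $m=n$ or $m\leq n-2$.
\end{proof}

The next statement is of Riemann--Roch type (compare \cite{BG22}). Its proof uses the $D$-module of graded traces of Kamnitzer--McBreen--Proudfoot \cite{KMP21}.

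\begin{prop}\label{prop.RR}
If $\alpha$ is isolated, then $c_1(N_\alpha)=\alpha\,c_0(N_\alpha)$.
\end{prop}

\begin{proof}
Let $\cH$ be the quotient of $A(0)\otimes\bC(t)$ by the relations $ab=t^kba$, where $a\in A(k)$ and $b\in A(-k)$. The operator $t\partial_t+h$ preserves the span of the relations, so $\cH$ is a differential module. The map $a\mapsto\tr(at^h\mid\Delta_\alpha)$ is a morphism of differential modules $\cH\to t^\alpha\bC(\!(t)\!)$. It sends $1$ to $t^\alpha H_{N_\alpha}(t)$. So it maps the differential submodule generated by $1$ into $t^\alpha\bC(t)$.

Extend scalars to $K\coloneqq\bC(\!(s^{1/d})\!)$ by $t=e^{-s}$, and put $\nabla\coloneqq s\partial_s-sh$ on $\cH_K$. We obtain a $K$-linear map $\tau\colon K\langle\nabla\rangle\cdot1\to K$ with
\[
\tau\nabla=s\partial_s\tau,\qquad \tau(1)=f\coloneqq e^{-\alpha s}H_{N_\alpha}(e^{-s}).
\]
We must show that $s^{1-n}$ does not occur in $f$.

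For $b\in B(0)$ of degree $i$, let $[b]\in\cH_K$ be $s^{i/d}$ times the class of $b$. Then $[\hbar b]=s[b]$ and $\nabla[b]=[Eb-hb]$. Let $\cH^+$ be the $\bC[[s^2]]$-module spanned by the $[b]$ with $b$ even. It is stable under $\nabla$, since $h$ is even and central in $B(0)$. For even $a\in B(k)$ and $b\in B(-k)$, the relation $[ab]=e^{-ks}[ba]$ reads
\begin{equation}\label{eq.tanh}
[\{a,b\}]+\frac2s\tanh\Bigl(\frac{ks}2\Bigr)[a\circ b]=0.
\end{equation}
The coefficient of $[a\circ b]$ lies in $k+s^2\bC[[s^2]]$.

By Lemma \ref{lem.finite}, an even element of $B(0)$ of large degree is a sum of terms $a\circ b$ with $k\neq0$, terms $\{a,b\}$ with $k=0$, and a multiple of $\hbar^2$. By \eqref{eq.tanh} and induction on the degree, $\cH^+$ is finitely generated over $\bC[[s^2]]$. Again by \eqref{eq.tanh}, $\cH^+/s^2\cH^+$ is a quotient of $H$, on which $\nabla$ acts as $E-h$. With $\beta$ as in Lemma \ref{lem.gap}, we get
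\[
\beta_j(\nabla)\cH^+\subset s^{2j}\cH^+,\qquad \beta_j(z)\coloneqq\prod_{i=0}^{j-1}\beta(z-2i).
\]

The submodule $\cH_1\coloneqq\bC[[s^2]]\langle\nabla\rangle\cdot1$ of $\cH^+$ is finitely generated. By the Artin--Rees lemma, $\beta_j(\nabla)\cdot1\in s^{2j-2j_0}\cH_1$ for some fixed $j_0$. Hence $\beta_j(s\partial_s)f\to0$ in the $s$-adic topology. So every exponent occurring in $f$ is a root of some $\beta_j$, and $1-n$ is not such a root.
\end{proof}

\subsection{The extremal module}

Proposition \ref{prop.RR} determines $\alpha$ only if $\dim N_\alpha=n$. To ensure this we use Gabber's maximality principle \cite{Bjo89,YZ99}, in the following form.

\emph{Let $\mathfrak A$ be a filtered algebra such that $\gr\mathfrak A$ is a finitely generated connected commutative Gorenstein algebra. Let $\cN$ be a module whose non-zero finitely generated submodules all have Gelfand--Kirillov dimension $r$, and let $\cV'$ be one of them. Then the sum of all finitely generated $\cV'\subset\cV''\subset\cN$ with $\dim\cV''/\cV'\leq r-2$ is finitely generated.}

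\begin{prop}\label{prop.full}
Suppose that $h$ is algebraic in $C$. Let $\alpha$ be a root of its minimal polynomial with the smallest real part. If $\alpha$ is isolated, then $\dim N_\alpha=n$.
\end{prop}

\begin{proof}
Let $\cN\coloneqq A[t^{\pm1}]\,t^h$ be the free left $A[t^{\pm1}]$-module on a symbol $t^h$. The rule $t^hb=t^kb\,t^h$ for $b\in A(k)$ makes it a module over $\mathfrak A\coloneqq(A\otimes A^{\mathrm{op}})[t]$. A non-zero finitely generated submodule has dimension $2n+1$. Indeed, it contains a free $A[t]$-module, and the weights occurring in the $i$-th filtered piece of $A$ are $O(i)$.

The operator
\[
\theta(a\,t^j\,t^h)\coloneqq a(j+h)\,t^j\,t^h
\]
commutes with $A\otimes A^{\mathrm{op}}$ and satisfies $\theta t=t(\theta+1)$. We use it as in the construction of the Kashiwara--Malgrange filtration.

Put $\cV\coloneqq\mathfrak A\cdot t^h$. The generator of $\cV/t\cV$ is killed by $A(<0)$ on the left and by $A(>0)$ on the right, and $\theta t^h=ht^h=t^hh$. So the minimal polynomial of $h\in C$ annihilates $\theta$ on $\cV/t\cV$. The part of $\cV/t\cV$ of degree zero in $t$ is $A/A\cdot A(<0)$, on which $\theta-\alpha$ has cokernel $\Delta_\alpha\neq0$. Therefore the generalized $\alpha$-eigenspace $\cQ$ of $\cV/t\cV$ is a non-zero direct summand.

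The modules $(\theta-\alpha)^i\cQ/(\theta-\alpha)^{i+1}\cQ$ are quotients of $\Delta_\alpha\otimes\Delta'_\alpha$, where
\[
\Delta'_\alpha\coloneqq A\big/\bigl(A(>0)\cdot A+(h-\alpha)A\bigr).
\]
The weight zero part of $\Delta'_\alpha$ is again $C/(h-\alpha)$. So Lemma \ref{lem.isotropic}, applied to $-h$, gives $\dim\Delta'_\alpha\leq n$. Assume that $\dim N_\alpha<n$. Then $\dim\cQ\leq2n-1$.

Let $\cV'$ be the kernel of $\cV\to\cQ$. An eigenvalue of $\theta$ on $\cV'/t\cV'$ is either $\alpha+1$ or a root different from $\alpha$. Hence it does not lie in $\alpha-\bZ_{\geq0}$. On $\cN/\cV'$ the operator $\theta$ is locally finite, and $t$ is surjective with kernel $t^{-1}\cV'/\cV'$. Thus, for each $j\geq0$, multiplication by $t$ is a bijection from the generalized $(\alpha-j-1)$-eigenspace of $\cN/\cV'$ to the generalized $(\alpha-j)$-eigenspace.

Let $\cQ_j\cong\cQ$ be the preimage of $\cV/\cV'$ under $t^j$ in the latter eigenspace. The sums $\cQ_0\oplus\dots\oplus\cQ_j$ form a strictly increasing sequence of finitely generated $\mathfrak A$-submodules of $\cN/\cV'$, of dimension at most $2n-1$. This contradicts the maximality principle.
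\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.weights}]
We use induction on $n$. We first show that
\begin{equation}\label{eq.claim}
\dim C/(h-\alpha)=\infty\quad\Longrightarrow\quad\operatorname{Re}\alpha>0.
\end{equation}
Under this hypothesis, $\Supp N_\alpha$ contains a $T$-fixed point $x\neq0$. Leaves are stable under the contracting action, so the leaf through $x$ has dimension $2m>0$. Let $\widetilde\Delta$ be the quotient of $B/(B\cdot B(<0)+B(h-\alpha\hbar))$ by its $\hbar$-torsion, so that $\widetilde\Delta/\hbar\widetilde\Delta=N_\alpha$. Its completion at $x$ is non-zero and torsion-free over $\bC[[\hbar]]$. Its generator $v$ is killed by $h-\alpha\hbar$ and, by continuity, by all elements of $\widehat B_x$ of negative weight.

Write $\widehat B_x\cong(\cW_m\otimes B_{S'})^\wedge$ as in Proposition \ref{prop.slice}. We may assume that $q_i$ has weight $w_i\geq0$. By Lemma \ref{lem.lift}, the action of $T$ on $B_{S'}$ has an integral Hamiltonian $h'$. Then
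\[
h=\sum_iw_i(q_ip_i+\hbar/2)+h'+c
\]
with $c$ central and even. The Poisson center of $\widehat\cO_{S,x}$ is $\bC$, so $c\in\bC[[\hbar^2]]$. Put $w\coloneqq\frac12\sum w_i$. Since $p_iv=0$ whenever $w_i>0$, we get $h'v=((\alpha-w)\hbar-c)v$.

If $h'=0$, then $\alpha=w$, and $w>0$ because $T$ acts non-trivially. If $h'\neq0$, the induction hypothesis gives a relation $\hbar^k\prod_j(h'-\alpha_j\hbar)v=0$ with $\operatorname{Re}\alpha_j>0$. So $(\alpha-w-\alpha_j)\hbar=c$ for some $j$. By parity, $\alpha=w+\alpha_j$. This proves \eqref{eq.claim}.

Let $\Sigma$ be the set of $\alpha$ with $\operatorname{Re}\alpha\leq0$ such that $h-\alpha$ is not invertible in $C$. By \eqref{eq.claim}, each $\alpha\in\Sigma$ is isolated. The character of the regular representation of $C/(h-\alpha)$ is then an $\alpha$-eigenvector for $h$ in $(C/[C,C])^*$. So $\Sigma$ is finite by Lemma \ref{lem.finite}. As $C$ has countable dimension, the uncountably many inverses $(h-\alpha)^{-1}$ are linearly dependent. Hence $h$ is algebraic in $C$.

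Let $b$ be its minimal polynomial. Suppose that $\Sigma\neq\emptyset$, and let $\alpha$ be a root of $b$ with the smallest real part. Then $\alpha\in\Sigma$, so $\dim N_\alpha=n$ by Proposition \ref{prop.full}. Propositions \ref{prop.RR} and \ref{prop.positive} give $\alpha=c_1(N_\alpha)/c_0(N_\alpha)>0$, a contradiction.
\end{proof}

We conclude by playing lowest weights against highest weights, as in \cite{VdB96,Hsu26}.

\begin{proof}[Proof of Theorem \ref{thm.nofd}]
Let $L\neq0$ be a finite dimensional $A$-module. An eigenvector of $h$ whose eigenvalue has the smallest real part is killed by $A(<0)$. By Theorem \ref{thm.weights}, all eigenvalues of $h$ on $L$ have positive real part. The same holds for $-h$, which is absurd.
\end{proof}

\section{Affine closures of cotangent bundles}\label{s.closure}

In this section $Y$ is as in Theorem \ref{thm.main}, $n\coloneqq\dim Y$ and $X\coloneqq\cZ_Y$. Scaling the fibers makes $X$ a graded symplectic variety with $d=1$ and $\cO(X)_0=\cO(Y)$. In particular $Z\coloneqq\Spec\cO(Y)$ is a normal variety.

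The open subsets $Y\subset Z$ and $T^*Y\subset X$ have complements of codimension at least two, since they have the same regular functions as the ambient varieties. Choose non-zero $f_1,f_2\in\cO(Y)$ which vanish on $Z\setminus Y$ and have no common divisor of zeros. Then $X_{f_i}=T^*(Y_{f_i})$. So the set $\{f_1=f_2=0\}\subset X$ contains $X_{\sing}$. It has codimension at least two, and $\{f_1,f_2\}=0$.

\subsection{Singularities}

\begin{prop}\label{prop.terminal}
The variety $X$ has terminal singularities.
\end{prop}

\begin{proof}
Suppose that $X$ has a leaf of codimension two. Near a general point of it, $X$ is analytically the quotient of a manifold $W$ by a finite group $\Gamma$ acting freely off $W^\Gamma$. The form $\omega$ extends to a symplectic form on $W$. The fixed locus $W^\Gamma$ is a symplectic submanifold of codimension two, and it equals $\{f_1=f_2=0\}$.

Let $D$ be a component of $\{f_1=0\}$ containing $W^\Gamma$. The vector field $\xi_{f_2}$ kills $f_1$, so it is tangent to $D$. This means that $df_2\wedge\omega^{n-1}$ vanishes on $D_{\reg}$. On the normalization of $D$, near a general point over $W^\Gamma$, we have $f_2=u^k$ for a local coordinate $u$. Hence $du\wedge\omega^{n-1}=0$, and $\omega^{n-1}$ vanishes on $\{u=0\}$. But $\{u=0\}\to W^\Gamma$ is generically a local isomorphism, a contradiction.
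\end{proof}

The next proposition is the main geometric step. If a slice had no torus, then the normal directions to the leaf would carry a flat connection. This would force every function vanishing on the leaf to have positive degree.

\begin{prop}\label{prop.torus}
Let $\cL\subset X_{\sing}$ be a leaf. Suppose that the formal neighborhood of $x\in\cL$ is that of $\bC^{2m}\times S$, where $S$ is a conical symplectic variety whose vertex is a leaf. Then $S$ has a non-zero integral Hamiltonian.
\end{prop}

\begin{proof}
Assume the contrary. Let $\fm$ be the ideal of the vertex of $S$. By Lemma \ref{lem.inner}, the algebraic group of graded Poisson automorphisms of $S$ contains no non-trivial torus. So the Hamiltonian derivations of degree zero are nilpotent on $\fm/\fm^2$. The homogeneous ones of non-zero degree are nilpotent too. By Jacobson's form of Engel's theorem \cite[Ch.~II, \S\,2]{Jac62}, the Lie algebra $\fm$ acts nilpotently on $\fm/\fm^2$, and hence on each $\fm^k/\fm^{k+1}$.

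Let $I$ be the ideal sheaf of $\cL$ in $X\setminus(\overline\cL\setminus\cL)$. Let $k\geq1$ be maximal such that $f_1$ is a section of $I^k$. Define coherent $\cO_\cL$-modules
\[
M_0\coloneqq I^k/I^{k+1},\qquad M_{j+1}\coloneqq\{I,M_j\}.
\]
They are stable under all $\xi_f$, so their supports are either empty or equal to $\cL$. The completion of $M_j$ at $x$ is $\bC[[p,q]]\otimes M_j^S$, where $M_0^S=\fm^k/\fm^{k+1}$ and $M_{j+1}^S=\{\fm,M_j^S\}$. Thus $M_j=0$ for large $j$. Consequently $f_1$ defines a non-zero section $u$ of $\cF\coloneqq M_j/M_{j+1}$ for some $j$.

Since $I$ acts trivially on $\cF$, the rule $\nabla_{\xi_f}\coloneqq\{f,\cdot\}$ defines a flat connection on $\cF$. The derivation $E$ also acts on $\cF$, and $\Theta\coloneqq E-\nabla_E$ is $\cO_\cL$-linear. By Lemma \ref{lem.inner}, at $x$ we have
\[
E=\tfrac12\sum(p_i\partial_{p_i}+q_i\partial_{q_i})+E_S+\xi_g
\]
for some $g$. The first and last terms act on $\cF$ through $\nabla$. So $\Theta$ is the constant operator $E_S$ on $M_j^S/M_{j+1}^S$. Therefore $\Theta$ is flat, and its eigenvalues are positive because $k\geq1$. As $Ef_1=0$, we obtain
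\begin{equation}\label{eq.ode}
\nabla_Eu=-\Theta u.
\end{equation}

Let $\widetilde\cL$ be the normalization of $\overline\cL$. It is non-negatively graded. By (F1), it is klt and $\widetilde\cL\setminus\cL$ has codimension at least two. Choose $y\in\cL$ with $u(y)\neq0$. Let $z\in\widetilde\cL$ be the limit of the orbit $r\cdot y$ of the scaling action as $r\to0^+$. By \eqref{eq.ode}, in a flat frame along this path we have $u=r^{-\Theta}u(y)$. This is unbounded.

On the other hand, by (F3), $z$ has a neighborhood $\Omega$ such that $\cF$ has finite monodromy on $\Omega\cap\cL$. A flat coordinate of $u$ then has finitely many branches. Their symmetric functions are holomorphic on $\Omega\cap\cL$, and they extend to $\Omega$ by normality. So the flat coordinates of $u$ are bounded near $z$, a contradiction.
\end{proof}

\subsection{Simplicity}

\begin{prop}\label{prop.quant}
There is an even quantization $B$ of $X$ with a filtered isomorphism $B/(\hbar-1)\cong\cD^{1/2}(Y)$ which is compatible with symbols.
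\end{prop}

\begin{proof}
The variety $X$ is Cohen--Macaulay and $X_{\sing}$ has codimension at least four. Hence $H^i(X_{\reg},\cO)=0$ for $i=1,2$. Under this vanishing, the canonical quantization of Bezrukavnikov--Kaledin \cite{BK04} is graded and even \cite[\S\S\,2.2--2.3]{Los12}. That is, $\cO_{X_{\reg}}$ has a $\bC^*$-equivariant formal quantization with an equivariant anti-involution $\sigma$, such that $\sigma(\hbar)=-\hbar$ and $\sigma\equiv\mathrm{id}\bmod\hbar$. Since $H^1(X_{\reg},\cO)=0$, its $\bC^*$-finite global sections form an even quantization $B$ of $X$.

For an affine open $Y'\subset Y$, we get in the same way an even quantization $B'$ of $T^*Y'$, with $B'_0=\cO(Y')$. A vector field $\xi$ on $Y'$ has a unique even lift $\hat\xi\in B'_1$. By uniqueness, these lifts satisfy \eqref{eq.half} in $B'/(\hbar-1)$. The resulting map $\cD^{1/2}(Y')\to B'/(\hbar-1)$ is bijective on associated graded algebras, and it is compatible with restriction.

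We thus obtain a filtered homomorphism $B/(\hbar-1)\to\cD^{1/2}(Y)$. The composition
\[
\cO(X)\longrightarrow\gr\cD^{1/2}(Y)\longrightarrow\cO(T^*Y)
\]
is the identity, and the second arrow is injective. So both arrows are bijective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Parts (1) and (2) are Propositions \ref{prop.terminal}, \ref{prop.torus} and \ref{prop.quant}. By (2), $\cD^{1/2}(Y)$ is a Noetherian domain.

Suppose that $J$ is a non-zero proper two-sided ideal. Let $J_\hbar\subset B$ be its Rees ideal, so that $B/J_\hbar$ has no $\hbar$-torsion. The zero set of the Poisson ideal $\gr J$ is a non-empty union of leaves in $X_{\sing}$. Choose a point $x$ on a leaf which is open in this set. Write $\widehat B_x\cong(\cW_m\otimes B_S)^\wedge$ as in Proposition \ref{prop.slice}, with $T$ acting trivially.

The completion $\widehat J$ of $J_\hbar$ is closed and $\hbar$-saturated, so it is stable under $\{p_i,\cdot\}$ and $\{q_i,\cdot\}$. By Taylor's formula it is topologically generated by $J_S\coloneqq\widehat J\cap\widehat B_S$. By the choice of $x$, the algebra $\widehat B_S/(J_S,\hbar)$ is non-zero and finite dimensional. Hence $\widehat B_S/J_S$ is free of finite positive rank over $\bC[[\hbar]]$.

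Let $d_S$ be the degree of $\hbar$ in $B_S$, and let a homogeneous $b\in B_S$ act on this module by $\hbar^{-\deg b/d_S}b$. We obtain a non-zero finite dimensional representation of $B_S/(\hbar-1)$ over $\bC(\!(\hbar^{1/d_S})\!)$. This algebra is finitely generated, so by the Nullstellensatz it has such a representation over $\bC$. This contradicts Proposition \ref{prop.torus} and Theorem \ref{thm.nofd}.
\end{proof}

\subsection{Examples}

The following examples show the role of the hypotheses.

\begin{example}
The half-form twist cannot be replaced by an arbitrary one. Let $\bC^*$ act on $\bC^{k+l}$ with $k$ weights $1$ and $l$ weights $-1$, where $k,l\geq2$, and let $Y$ be the regular locus of the quotient. Then $\cZ_Y$ is the minimal nilpotent orbit closure in $\mathfrak{sl}_{k+l}$ \cite{FL26}. A partial Fourier transform identifies the rings of differential operators on the line bundles on $Y$ with the rings $\cD(\bP^{k+l-1},\cO(j))$, $j\in\bZ$. For $j\geq0$ these have finite dimensional modules.
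\end{example}

\begin{example}
Terminality is needed in Theorem \ref{thm.nofd}. The homogenized enveloping algebra of $\mathfrak{sl}_2$ modulo its Casimir element is an even quantization of $\bC^2/\{\pm1\}$, and it has the trivial representation.
\end{example}

\begin{example}
Theorem \ref{thm.main}\,(1) restricts the singularities that affine closures can have. Let $\Gamma\subset\mathrm{Sp}(W)$ be a finite group acting irreducibly on $W\neq0$. There is no invariant quadratic form, so $W/\Gamma$ has no non-zero integral Hamiltonian. Hence it is not a transversal slice of any symplectic $\cZ_Y$ with $Y$ quasi-affine.
\end{example}

\section{Differential operators on reductive quotients}\label{s.quot}

Let $G$, $V$ and $Z$ be as in Theorem \ref{thm.quot}. Put $Y\coloneqq Z_{\reg}$ and $n\coloneqq\dim Y$. It remains to check the hypothesis of Theorem \ref{thm.main}. For $2$-large actions this is \cite[Theorem 1.1]{FL26}. In general we use the minimal model program, which was applied to affine closures of cotangent bundles in \cite{FL25b}.

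\begin{lem}\label{lem.regular}
There is a finitely generated subalgebra $P\subset\cO(T^*Y)$ with the following property. The Liouville form $\eta$ of $T^*Y$ is regular at every divisorial valuation ring $O$ of $\bC(T^*Y)$ containing $P$.
\end{lem}

\begin{proof}
Let $V^\circ$ be the open set on which the quotient map is a smooth morphism to $Y$. Let $N\subset T^*V$ be the closure of $V^\circ\times_YT^*Y$. The dominant $G$-invariant map $N\dashrightarrow T^*Y$ pulls $\eta$ back to the restriction of the Liouville form of $T^*V$. An invariant symmetric tensor on $V$ defines a symmetric multiderivation of $\cO(Z)$. So the finitely generated algebra $P\coloneqq\cO(N)^G$, which is a quotient of $\cO(T^*V)^G$, lies in $\cO(T^*Y)$.

Let $O\supset P$ have uniformizer $u$. As $G$ is reductive, the subring $O\cdot\cO(N)$ of $\bC(N)$ has invariants $O\cdot P=O$. Hence $u$ is not invertible in it. Localizing its normalization at a height one prime containing $u$, we get a divisorial valuation ring $O'\supset\cO(N)$ dominating $O$. The pull-back of $\eta$ is regular at $O'$.

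Write $\eta=a_0\,du/u+\sum a_i\,dx_i$, where the $x_i\in O$ lift a transcendence basis of the residue field. The forms $du/u$ and $dx_i$ are part of a basis of the logarithmic differentials of $O'$. So all the $a_i$ lie in $O'$, and $a_0$ lies in its maximal ideal. Thus $\eta$ is regular at $O$.
\end{proof}

\begin{prop}\label{prop.sympl}
The affine closure $\cZ_Y$ is a symplectic variety.
\end{prop}

\begin{proof}
After enlarging $P$, we may assume that $X_0\coloneqq\Spec P$ is normal and contains $T^*Y$ as an open subset. Choose a projective resolution $\widetilde X\to X_0$ which is an isomorphism over $T^*Y$, such that $D\coloneqq\widetilde X\setminus T^*Y$ is a simple normal crossing divisor. By Lemma \ref{lem.regular}, the canonical divisor $K\coloneqq\operatorname{div}((d\eta)^n)$ is effective. It is supported on $D$.

A klt pair which is projective and birational over a base has a log canonical model over it \cite[Theorem 1.2]{BCHM}. Let $X_1$ be that of $(\widetilde X,\frac12D)$ over $X_0$. The map $\widetilde X\dashrightarrow X_1$ extracts no divisor and is an isomorphism over $T^*Y$. The image $D_1$ of $K+\frac12D$ is ample, and its support is the union of all the prime divisors in $X_1\setminus T^*Y$.

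Hence $X_1\setminus\Supp D_1$ is a normal affine variety in which the complement of $T^*Y$ has codimension at least two. So it equals $\cZ_Y$. The form $d\eta$ extends to a symplectic form on its regular locus. By Lemma \ref{lem.regular}, it extends to a regular form on any resolution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.quot}]
Part (1) follows from Proposition \ref{prop.sympl} and Theorem \ref{thm.main}.

For (2), cover $Z$ by open sets $Z_f=V_f\quo G$ on which some $mK_Z$ has a generator $\nu$. The assignment $\hat\xi\mapsto\xi+\frac1{2m}(L_\xi\nu)/\nu$ identifies $\cD^{1/2}(Y_f)$ with $\cD(Y_f)=\cD(Z_f)$. So these rings are simple by (1). They are the Ore localizations of $\cD(Z)$ at the locally ad-nilpotent elements $f$. A non-zero ideal of $\cD(Z)$ therefore contains a power of each $f$, and hence contains $1$.
\end{proof}

\appendix

\section{An inequality for Hilbert series}\label{s.app}

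We keep the notation of \S\,\ref{s.weights}.

\subsection{The attracting set}

\begin{lem}\label{lem.isotropic}
For each leaf $\cL$ of $S$, the set $\Lambda\cap\cL$ is isotropic. Hence $\dim\Lambda\leq n$ and $\dim(\Lambda\cap S_{\sing})\leq n-2$. Moreover $R(<0)\neq0$.
\end{lem}

\begin{proof}
The closure of a component of $\Lambda\cap\cL$ is stable under $T$ and under the contracting $\bC^*$. Choose an equivariant projective resolution $\widetilde\Lambda$ of it which maps to a resolution of $\overline\cL$. By (F1), the symplectic form of $\cL$ pulls back to a regular $T$-invariant form on $\widetilde\Lambda$.

Every $T$-orbit in $\widetilde\Lambda$ has a limit in the projective fiber over $0$. On the open Bia{\l}ynicki-Birula cell, an invariant regular form is pulled back from the fixed component $F$, which is smooth and projective. The contracting $\bC^*$ acts trivially on $H^0(F,\Omega^2_F)$, while our form has degree $d>0$. So the form is zero.

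On each leaf, $dh$ vanishes at the $T$-fixed points. So $h=Eh$ vanishes on $S^T$. If $R(<0)=0$, then every orbit closure meets $S^T$, which forces $h=0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.positive}}\label{ss.Frob}

Write $N=R/I$. Spread out and pass to a general geometric fiber over a field $\Bbbk$ of characteristic $p>0$. This preserves $H_N$, the dimension bounds of Lemma \ref{lem.isotropic} and the fact that $R(<0)\neq0$. The ring $R$ remains a Gorenstein domain whose canonical module has a generator of weight zero, namely $\omega^n$.

Let $r$ be a power of $p$, and let $F^*$ be pull-back by the $r$-th power map. It multiplies weights by $r$, and $F^*N=R/I^{[r]}$. The next lemma expresses the familiar fact that $F^*$ acts as an Adams operation (cf.\ \cite{GS87}).

\begin{lem}\label{lem.Adams}
We have $c_0(F^*N)=r^nc_0(N)$ and $c_1(F^*N)=r^{n+1}c_1(N)$.
\end{lem}

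\begin{proof}
Work in the Grothendieck group of bigraded modules supported on $\Lambda$, modulo those of dimension at most $n-2$. The functionals $c_0$ and $c_1$ are defined on it. So is $F^*$, because Frobenius is flat on $S_{\reg}$ and $\dim(\Lambda\cap S_{\sing})\leq n-2$. For the same reason, $F^*$ commutes with
\[
\mathbb D[M]\coloneqq\sum_i(-1)^{i-n}[\Ext^i_R(M,R)].
\]
Graded duality gives $H_{\mathbb D[M]}(t)=(-1)^nH_M(t^{-1})$. Hence $c_1\circ\mathbb D=-c_1$.

Over a regular local ring of dimension $j$, the functor $F^*$ multiplies lengths by $r^j$. This proves the formula for $c_0$. It also proves the formula for $c_1$ on modules of dimension $n-1$. That formula holds on the classes $(t^a-1)[M]$ as well, where $t^a$ denotes a shift of weights. Indeed, $c_1((t^a-1)[M])=-a\,c_0(M)$ and $F^*t^a=t^{ra}F^*$.

Now $[N]$ and $\mathbb D[N]$ have the same generic lengths in dimension $n$. By prime filtrations, $[N]-\mathbb D[N]$ is a combination of classes of the two kinds just considered, up to shifts of degree, which do not affect $c_1$. Applying the formula to this class gives $2c_1(F^*N)=2r^{n+1}c_1(N)$.
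\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.positive}]
Let $y_1,\dots,y_l$ be bihomogeneous elements, of positive degree and non-positive weight, which generate the ideal generated by all such elements. The ring $R/(y)$ is positively graded by weight and has dimension $n$. Choose a system of parameters $g_1,\dots,g_n\in R(w)$ for it, with $w>0$.

There is an $a_0$ such that $R(k)\subset(g)+(y)$ for all $k>a_0$. The coefficients of the $y_j$ in such an expression have weight at least $k$, so we can iterate. This gives
\[
R(k)\subset(g)+(y)^j\qquad\text{for all }k>a_0\text{ and all }j.
\]
Consequently, a cyclic module supported on $\Lambda$, with generator of weight $a$, is a finite $\Bbbk[g]$-module generated in weights at most $a+a_0$.

Let $\rho\coloneqq w^nc_0(N)r^n$ be the rank of $F^*N$ over $\Bbbk[g]$. Fix a bihomogeneous $0\neq z\in R(<0)$. At a generic point of $\Supp N$ of dimension $n$, the local ring of $R/(z)$ has dimension $n-1$. So $F^*N/zF^*N$ has rank $O(r^{n-1})$, and $F^*N/z^jF^*N$ has at most $j$ times that rank. Hence there is an $\varepsilon>0$, independent of $r$, such that $z^jF^*N$ has rank at least $\rho/2$ for $j\coloneqq\lfloor\varepsilon r\rfloor$.

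It follows that $F^*N$ contains a graded free $\Bbbk[g]$-module of rank $\rho$ whose generators have weights $a_i\leq a_0$, with $a_i\leq a_0-j$ for at least half of them. The quotient has dimension at most $n-1$, so its contribution to $c_1$ is non-negative. Expanding $t^{a_i}/(1-t^w)^n$ at $t=e^{-s}$, we obtain
\[
c_1(F^*N)\geq\frac1{w^n}\sum_{i=1}^{\rho}\Bigl(\frac{nw}2-a_i\Bigr)\geq c_0(N)\,r^n\Bigl(\frac j2-a_0\Bigr).
\]
Divide by $r^{n+1}$ and let $r\to\infty$. Lemma \ref{lem.Adams} gives $c_1(N)\geq\varepsilon\,c_0(N)/2>0$.
\end{proof}

\begin{thebibliography}{MVdB98}

\bibitem[BCHM10]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, and J.~McKernan. Existence of minimal models for varieties of log general type. \emph{J. Amer. Math. Soc.}, 23:405--468, 2010.

\bibitem[Bea00]{Bea00} A.~Beauville. Symplectic singularities. \emph{Invent. Math.}, 139:541--549, 2000.

\bibitem[BG22]{BG22} V.~Baranovsky and V.~Ginzburg. Chern character of quantizable sheaves. Preprint, 2022.

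\bibitem[Bj\"o89]{Bjo89} J.-E. Bj\"ork. The Auslander condition on Noetherian rings. In \emph{Lecture Notes in Math.} 1404, pages 137--173. Springer, 1989.

\bibitem[BK04]{BK04} R.~Bezrukavnikov and D.~Kaledin. Fedosov quantization in algebraic context. \emph{Mosc. Math. J.}, 4:559--592, 2004.

\bibitem[Bra21]{Bra21} L.~Braun. The local fundamental group of a Kawamata log terminal singularity is finite. \emph{Invent. Math.}, 226:845--896, 2021.

\bibitem[ES10]{ES10} P.~Etingof and T.~Schedler. Poisson traces and $D$-modules on Poisson varieties. With an appendix by I.~Losev. \emph{Geom. Funct. Anal.}, 20:958--987, 2010.

\bibitem[FL25a]{FL25a} B.~Fu and J.~Liu. The affine closure of cotangent bundles of horospherical spaces. arXiv:2502.06383, 2025.

\bibitem[FL25b]{FL25b} B.~Fu and J.~Liu. Symplectic singularities arising from algebras of symmetric tensors. \emph{J. Math. Pures Appl.}, 204:103794, 2025.

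\bibitem[FL26]{FL26} B.~Fu and J.~Liu. Hamiltonian reductions as affine closures of cotangent bundles. arXiv:2601.03068, 2026.

\bibitem[GS87]{GS87} H.~Gillet and C.~Soul\'e. Intersection theory using Adams operations. \emph{Invent. Math.}, 90:243--277, 1987.

\bibitem[Hsu26]{Hsu26} C.-H. Hsu. Weyl algebras on Braverman--Kazhdan spaces. arXiv:2606.01206, 2026.

\bibitem[Jac62]{Jac62} N.~Jacobson. \emph{Lie algebras}. Interscience, 1962.

\bibitem[Kal06]{Kal06} D.~Kaledin. Symplectic singularities from the Poisson point of view. \emph{J. Reine Angew. Math.}, 600:135--156, 2006.

\bibitem[KMP21]{KMP21} J.~Kamnitzer, M.~McBreen, and N.~Proudfoot. The quantum Hikita conjecture. \emph{Adv. Math.}, 390:107947, 2021.

\bibitem[Lev81]{Lev81} T.~Levasseur. Anneaux d'op\'erateurs diff\'erentiels. In \emph{Lecture Notes in Math.} 867, pages 157--173. Springer, 1981.

\bibitem[LMBM21]{LMBM} I.~Losev, L.~Mason-Brown, and D.~Matvieievskyi. Unipotent ideals and Harish-Chandra bimodules. arXiv:2108.03453, 2021.

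\bibitem[Los12]{Los12} I.~Losev. Isomorphisms of quantizations via quantization of resolutions. \emph{Adv. Math.}, 231:1216--1270, 2012.

\bibitem[Los17]{Los21} I.~Losev. Derived equivalences for symplectic reflection algebras. arXiv:1704.05144, 2017.

\bibitem[LS89]{LS89} T.~Levasseur and J.~T. Stafford. Rings of differential operators on classical rings of invariants. \emph{Mem. Amer. Math. Soc.}, 81(412), 1989.

\bibitem[LS06]{LS06} T.~Levasseur and J.~T. Stafford. Differential operators and cohomology groups on the basic affine space. In \emph{Studies in Lie theory}, Progr. Math. 243, pages 377--403. Birkh\"auser, 2006.

\bibitem[MR01]{MR} J.~C. McConnell and J.~C. Robson. \emph{Noncommutative Noetherian rings}. Amer. Math. Soc., 2001.

\bibitem[MVdB98]{MVdB98} I.~Musson and M.~Van den Bergh. Invariants under tori of rings of differential operators and related topics. \emph{Mem. Amer. Math. Soc.}, 136(650), 1998.

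\bibitem[Nam01]{Nam01} Y.~Namikawa. A note on symplectic singularities. arXiv:math/0101028, 2001.

\bibitem[PS17]{PS17} N.~Proudfoot and T.~Schedler. Poisson--de Rham homology of hypertoric varieties and nilpotent cones. \emph{Selecta Math.}, 23:179--202, 2017.

\bibitem[Sch95]{Sch95} G.~W. Schwarz. Lifting differential operators from orbit spaces. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 28:253--305, 1995.

\bibitem[SVdB97]{SVdB97} K.~E. Smith and M.~Van den Bergh. Simplicity of rings of differential operators in prime characteristic. \emph{Proc. London Math. Soc.}, 75:32--62, 1997.

\bibitem[VdB96]{VdB96} M.~Van den Bergh. Some rings of differential operators for $\mathrm{Sl}_2$-invariants are simple. \emph{J. Pure Appl. Algebra}, 107:309--335, 1996.

\bibitem[XZ26]{XZ26} C.~Xu and Z.~Zhuang. Stable degeneration, non-degenerate forms, and Kaledin's conjecture. With an appendix by H.~Guenancia. arXiv:2606.02401, 2026.

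\bibitem[YZ99]{YZ99} A.~Yekutieli and J.~J. Zhang. Rings with Auslander dualizing complexes. \emph{J. Algebra}, 213:1--51, 1999.

\end{thebibliography}
\end{document}
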